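\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{thm}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sL}{\mathcal L}
\newcommand{\sT}{\mathcal T}
\newcommand{\sB}{\mathcal B}
\newcommand{\Swan}{\mathsf{Swan}}
\newcommand{\Alt}{\mathsf A}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title[Prescribed monodromy and bounded slopes]{Local systems on the affine line with prescribed finite monodromy and bounded slopes}
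\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give two constructions of covers of the affine line in characteristic $p>0$ which keep the ramification under control. From them we deduce that every finite simple group of order divisible by $p$ is the monodromy group of a local system on $\A^1$ whose slopes are bounded in terms of $p$ alone. We also show that every finite group $G$ normally generated by a $p$-subgroup $P$ occurs with inertia group $P$ and with slopes at most $C(P)\log|G|$. Up to the constants, both bounds are best possible.
\end{abstract}

\tableofcontents

\section*{Introduction}
Katz, Rojas-Le\'on and Tiep \cite{KRT} realize the Conway group $\mathrm{Co}_3$, in characteristic $3$, by a local system on $\A^1$ with slopes at most $23/22$. By Raynaud's theorem \cite{Ra}, every simple group of order divisible by $p$ is the monodromy group of some local system on $\A^1$, but that theorem does not say how ramified the local system must be. We show that the slopes can be bounded independently of the simple group (Theorem \ref{simple}, Corollary \ref{locsys}). For arbitrary finite groups, we find the correct order of growth (Theorem \ref{general}).

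Section 1 fixes notation and gives the lower bounds. Section 2 shows that patching $n$ covers costs a factor linear in $n$. Section 3 bounds the slope for two-generator groups with cyclic Sylow $p$-subgroups, by removing one branch point from a degenerating cover. Section 4 uses the classification of finite simple groups to show that subgroups of essentially this kind suffice for generation. In Section 5 we recall earlier work and prove the main theorems. Our constants depend on $p$, and we do not claim that the local systems are rigid or defined over $\F_p$.

\section{Notation, and some general lemmas}
Let $k$ be an algebraically closed field of characteristic $p$. Write $\pi$ for $\pi_1(\A^1/k)$, and $I(\infty)$ for the absolute Galois group of $k((1/x))$, with its map to $\pi$. For a finite group $G$, a \emph{$G$-cover} is a continuous surjection $\rho:\pi\to G$, or equivalently a connected $G$-torsor on $\A^1$. Its \emph{inertia group} is $\rho(I(\infty))$. Its \emph{slope} is the largest upper numbering break of $\rho|_{I(\infty)}$. This is also the largest $I(\infty)$-slope of the $\ell$-adic local system attached to any faithful representation of $G$. By the Hurwitz formula, a $G$-cover of slope $\sigma$ and genus $g$ has
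$$2g-2\le(\sigma-1)|G|.$$

For a $p$-subgroup $P\ne1$ of $G$, let $\sigma(G,P)$ be the least slope of a $G$-cover with inertia group $P$, or $\infty$ if there is none. Put $\sigma(G,a):=\sigma(G,\gen a)$. By spreading out and specializing, these numbers are independent of $k$. As $\P^1$ is simply connected, $\sigma(G,P)$ can be finite only if $G=\gen{P^G}$, that is, if $P$ \emph{normally generates} $G$.

We use two facts from Artin--Schreier--Witt theory. A character $I(\infty)\to\Z/p^r$ of slope $\le h$ extends to a character of $\pi$, given by a Witt vector of polynomials of degree $\le h$. A surjection $I(\infty)\to\Z/p$ of slope $h$ lifts to a surjection onto $\Z/p^r$ of slope $p^{r-1}h$.

\begin{lem}[Lower bounds]\label{lower}\
\begin{enumerate}[\rm(i)]
\item If $G\neq1$, every $G$-cover has slope $\ge1$. If the slope is $1$, then $G$ is the last nontrivial ramification group at $\infty$.
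\item For each $p$-group $P\ne1$ there are $c>0$ and arbitrarily large groups $G$, normally generated by $P$, such that every $G$-cover has slope $\ge c\log|G|$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $V$ be a nontrivial irreducible representation of $G$ over $\overline{\Q_\ell}$ or $\F_\ell$, with $\ell\ne p$. The Euler--Poincar\'e formula gives
$$\dim H^1(\A^1,V)=\Swan_\infty(V)-\dim V.$$
So the slope is $\ge1$. If it is $1$, then all slopes of every such $V$ are $1$. The ramification group $I(\infty)^1$ then has only one line of invariants in the regular representation, so it maps onto $G$.

For (ii), take a nontrivial simple $\F_\ell[P]$-module $V$, and $G=V^n\rtimes P$. A $G$-cover of slope $\sigma$ gives $n$ cocycles $\pi\to V$. By surjectivity, their classes are linearly independent. Hence $n\le(\sigma-1)\dim V$.
\end{proof}

\begin{lem}[Lifting Lemma]\label{lift}
Let $Q$ be a normal $p$-subgroup of a finite group $H$. Let $\bar\rho:\pi\to H/Q$ be a homomorphism, and let $\lambda:I(\infty)\to H$ lift its restriction to $I(\infty)$. Then $\bar\rho$ has a lift $\rho:\pi\to H$ which restricts to $\lambda$.
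\end{lem}
\begin{proof}
By induction we may assume that $Q$ is elementary abelian. A curve over $k$, affine or proper, has $p$-cohomological dimension $\le1$ \cite[X, 5.1, 5.2]{SGA4}. So some lift exists. Its restriction differs from $\lambda$ by a class in $H^1(I(\infty),Q)$. That class comes from $H^1(\A^1,Q)$, because $H^2(\P^1,j_!Q)=0$. Twist the lift by it, and conjugate by an element of $Q$.
\end{proof}

\section{A patching criterion, with bounds}
Patching along a $p$-group goes back to Raynaud \cite{Ra} and Harbater \cite{Ha}. To make it quantitative, we interpolate in the parameter space of a generic torsor, cf.\ \cite{Sa}.

\begin{lem}\label{generic}
Let $|P|=p^N$. There are a $P$-torsor $E\to\A^N$ over $\F_p$ and a constant $c$ with the following properties.
\begin{enumerate}[\rm(i)]
\item Every $P$-torsor over an affine $\F_p$-scheme is a pullback of $E$.
\item If $\phi:\A^1\to\A^N$ has degree $\le D$, with $D\ge1$, then $\phi^\star E$ has slope $\le cD$.
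\item Let $\phi,\phi'$ be maps to $\A^N$ from an affinoid over a complete valued field of characteristic $p$. If $R>1$, $|\phi|\le R$ and $|\phi-\phi'|\le R^{-c}$, then $\phi^\star E\cong\phi'^\star E$.
\end{enumerate}
\end{lem}
\begin{proof}
We construct $E$ as an affine space with coordinates $y_j$, mapping to $\A^N$ by
\begin{equation}\label{triang}
u_j=y_j^p-y_j-F_j(y_1,\ldots,y_{j-1}),\qquad 1\le j\le N,
\end{equation}
for polynomials $F_j$. Let $C<P$ be central of order $p$, and let $\bar E\to\A^{N-1}$ be the torsor for $P/C$. Since $H^2(\A^{N-1},C)=0$, it lifts to a $P$-torsor. This lift is given over $\bar E$ by an equation $y_N^p-y_N=F_N$. Twist it by the Artin--Schreier $C$-torsor of a new variable $u_N$. Two lifts of a $P/C$-torsor differ by a $C$-torsor, and on an affine scheme every $C$-torsor is Artin--Schreier. This gives (i). Below, the $c_i$ depend only on $E$.

(ii) Let $v$ be a valuation of $\phi^\star E$ above $\infty$, with $v(1/x)=1$. By \eqref{triang}, $v(y_j)\ge-c_1D$, where we take $c_1D$ to be an integer. For $1\ne g\in P$, the polynomials $gy_j-y_j$ generate the unit ideal. So $v(gy_j-y_j)\le c_2D$ for some $j$. Thus $g$ moves the integral element $x^{-c_1D}y_j$ by an element of valuation $\le(c_1+c_2)D$. The lower breaks, and hence the upper ones, are therefore at most $|P|(c_1+c_2)D$.

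(iii) On $\phi^\star E$ we have $|y_j|\le R^{c_3}$. A solution $y'=y+\eta$ of \eqref{triang} over $\phi'$ must satisfy $\eta_j^p-\eta_j=e_j$, where
$$e_j=\phi_j'-\phi_j+F_j(y+\eta)-F_j(y)$$
involves only $\eta_1,\ldots,\eta_{j-1}$. For $c$ large we find successively that $|e_j|\le R^{c_4-c}<1$, and we take $\eta_j=-\sum_{i\ge0}e_j^{p^i}$. Two solutions over $\phi'$ at distance $<1$ coincide. Since $P$ acts by polynomials, $g(y')$ and $(gy)'$ are at distance $<1$ for $c$ large. So $y\mapsto y'$ is a morphism of torsors.
\end{proof}

\begin{thm}[Patching criterion]\label{patch}
For each $p$-group $P\neq1$ there is a constant $c(P)$ with the following property. Suppose $G=\gen{P,H_1,\ldots,H_n}$ with $n\ge1$, and $\sigma(H_i,a_i)\le h$ for elements $1\ne a_i\in P\cap H_i$. Then $\sigma(G,P)\le c(P)hn$.
\end{thm}
\begin{proof}
Add all nontrivial cyclic subgroups of $P$ to the list of the $H_i$. This changes $n$ and $h$ by factors bounded in terms of $P$.

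Let $Y_i$ be an $H_i$-cover with inertia group $\gen{a_i}$ and slope $\le h$, on a line with coordinate $x_i$. Let $W_i$ be the $\gen{a_i}$-cover with the same restriction to $I(\infty)$. It is given by a Witt vector of polynomials of degree $\le h$. Apply Lemma \ref{generic}(i) to the torsors induced from the universal Witt vector torsors of the cyclic subgroups of $P$. We get $\Ind^PW_i\cong\phi_i^\star E$, where $\phi_i\in k[x_i]^N$ has degree at most an integer $D=O_P(h)$.

Let $K$ be the completed algebraic closure of $k((s))$, with $|s|<1$. Choose distinct $\alpha_i\in k$ and put $x_i=(x-\alpha_i)/s^2$. In $\P^1_K$, let $\Delta_i$ be the disc $|x-\alpha_i|\le|s|$ and $C_i$ the circle $|x-\alpha_i|=|s|$. Let $U$ be the complement of the corresponding open discs. Every series in $k((1/x_i))$ converges on $C_i$, so $Y_i\cong\Ind^{H_i}W_i$ there. Both $Y_i$ and $W_i$ are connected over $\Delta_i$, since they have connected reduction over $|x_i|\le1$.

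Take $c$ from Lemma \ref{generic}, and $M=\lceil(c+2)D\rceil$. By Hermite interpolation there is $\Phi\in K[x]^N$ of degree $<nM$ with
$$\Phi\equiv\phi_i(x_i)\mod(x-\alpha_i)^M\quad\text{for all }i.$$
The interpolation operator is defined over $k$. So the coefficients of $\Phi$, like those of the $\phi_i(x_i)$, are at most $|s|^{-2D}$ in absolute value. On $\Delta_i$ we therefore have
$$|\phi_i|\le|s|^{-D},\qquad|\Phi-\phi_i|\le|s|^{M-2D}\le|s|^{cD}.$$
By Lemma \ref{generic}, $W:=\Phi^\star E$ has slope $\le cnM$ and is isomorphic to $\Ind^PW_i$ over $\Delta_i$. Its monodromy group contains a conjugate of each cyclic subgroup of $P$, so it is $P$. A $P$-cover is totally ramified at $\infty$. Hence $W$, normalized at $\infty$, is connected over $U$.

Glue $\Ind^GW$ over $U$ to the $\Ind^GY_i$ over the $\Delta_i$, identifying both with $\Ind^GW_i$ over $C_i$. By rigid GAGA the result is algebraic. The component containing $W|_U$ contains each $Y_i|_{\Delta_i}$, so its stabilizer is $G$. We obtain a $G$-cover over $K$ with inertia group $P$ and slope $\le cnM$.
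\end{proof}

\section{Groups with cyclic Sylow subgroups}
The idea of degenerating a cover and examining its ``tails'' is Raynaud's \cite{Ra}. Pries \cite{Pr} used it in equal characteristic, for Sylow subgroups of order $p$. Here we keep all the tails, and alter the cover between them so that one branch point disappears.

\begin{thm}\label{cyclic}
Suppose $G$ has cyclic Sylow $p$-subgroups and is generated by two elements $t,t'$ of order $p$. Then
$$\sigma(G,t)\le c_0:=(8p)^{2p-2}.$$
\end{thm}
\begin{proof}
\emph{Step 1. A cover with two branch points.}
Work first over the completed algebraic closure $K_0$ of $k((s))$, with $|s|<1$. Take the $\gen t$-cover $w^p-w=sx$ of $|x|\ge1$, and the $\gen{t'}$-cover $w^p-w=s/x$ of $|x|\le1$. Both split over $|x|=1$. Induce them to $G$ and glue. Since $G=\gen{t,t'}$, we get a connected algebraic $G$-Galois cover $f:Y\to X=\P^1$. It is branched only at $\infty$ and $0$, with these two local equations.

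Now give the abstract field $K_0$ another absolute value, trivial on $k$, for which $|s|>1$. Let $K$ be the completion. From here on $X$ and $Y$ are Berkovich curves over $K$, and logarithms are to the base $|s|$.

\smallskip
\emph{Step 2. A piecewise affine function.}
By semistable reduction there is a finite tree $\Gamma\subset X$, containing the \emph{spine} $[0,\infty]$, such that $\Gamma$ and $f^{-1}(\Gamma)$ are skeleta. Each open edge of $\Gamma$ is the skeleton of an annulus, or of a punctured disc at $0$ or $\infty$. The components of $X\setminus\Gamma$ are open discs. The inverse images of these annuli and discs are disjoint unions of annuli and discs. Lengths on $X$ are measured by the logarithm of the radius. For a vertex $v\neq0,\infty$ and a direction $e$ at $v$, write $n_v$ and $n_e$ for the local degrees of $f$, and $\partial_e$ for the derivative leaving $v$.

Let $d\ge0$ be minus the logarithm of the different function of \cite{CTT}, viewed on $X$. It is continuous on $\Gamma\setminus\{0,\infty\}$ and additive in towers. At a vertex, $d(v)=0$ if and only if the residue field extension is separable. If $f$ is given on an annulus by $z\mapsto\varphi(z)$, then $d=-\log|z\varphi'/\varphi|$ there. As $\varphi'$ has no zeros, $d$ is affine on each open edge $e$. It is positive there if $p\mid n_e$, and zero otherwise. Let $y$ lie above $v$, with residue curve of genus $g_y$. The local Riemann--Hurwitz formula \cite[Thm.~4.5.4]{CTT} reads
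\begin{equation}\label{RH}
\frac{2g_y-2}{n_v}+2=\sum_e\Bigl(\partial_ed+1-\frac1{n_e}\Bigr).
\end{equation}
A direction into a disc of $X\setminus\Gamma$ contributes $0$, because $|\varphi'|$ is constant on a disc above it. So we may sum over the edges of $\Gamma$ at $v$.

To each $y\in f^{-1}(\Gamma)$ with $d>0$ we attach a subgroup $T_y$ of order $p$. Above an open edge, the stabilizer of the annulus has a normal Sylow $p$-subgroup, which is cyclic and nontrivial. Above a vertex, the subgroup of the stabilizer $G_y$ acting trivially on the residue curve is a nontrivial cyclic $p$-group, and it stabilizes every branch at $y$. In either case let $T_y$ be the subgroup of order $p$. Then $T_y$ is locally constant, and $T_{gy}=gT_yg^{-1}$.

Let $d'$ be the analogue of $d$ for $Y/T_y\to X$, taken at the image of $y$. Put
$$\delta:=\frac{pd-d'}{p-1}\ \text{ where }d>0,\qquad\delta:=0\ \text{ where }d=0.$$
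Since $0\le d'\le d$, we have $d\le\delta\le2d$. So $\delta$ is continuous, and affine on each edge. It has the following two properties.

\smallskip
(A) \emph{If $d(v)>0$, then $\sum_e(\partial_e\delta+1)=2$, summed over the edges at $v$.}

Indeed, passing to $Y/T_y$ divides $n_v$ and each $n_e$ by $p$. It leaves $g_y$ unchanged, as the residue extension is purely inseparable. Subtract \eqref{RH} for $Y/T_y$ from $p$ times \eqref{RH} for $Y$.

\smallskip
(B) \emph{If $d(v)=0$, the residue curve of $y$ is a $G_y$-Galois cover of the projective line, ramified only at points corresponding to edges. If it is wildly ramified at $e$, with largest upper break $\sigma$, then $\partial_e\delta=\sigma$, and $(p-1)\sigma\in\Z$.}

In a disc direction, $\partial_ed=1/n_e-1$ must be $\ge0$, so $n_e=1$. At an edge $e$, let $I$ be the inertia group and $T$ its subgroup of order $p$. Use lifts of local parameters as coordinates. The reduction of $z\varphi'/\varphi$ then shows that $n_e\partial_ed$ is the Swan conductor of the regular representation of $I$. Likewise $(n_e/p)\partial_ed'$ is that of $I/T$. As $T$ is the last nontrivial ramification group, the difference is $n_e(1-1/p)\sigma$. Hence $\partial_e\delta=\sigma$. The centralizer in $I$ of its Sylow $p$-subgroup is abelian, of index dividing $p-1$. So the last assertion follows from the Hasse--Arf theorem.

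\smallskip
\emph{Step 3. The tails.}
A \emph{tail} is a vertex $b$ off the spine with $d(b)=0$, such that $d>0$ on the edge leading from $b$ toward the spine. For an edge $e$ off the spine, let $\sigma_e$ be the derivative of $\delta$ on $e$ toward the spine. For the edge leaving a tail $b$, write $\sigma_e=1+\varepsilon_b$. We claim that for each $e$ off the spine, one of the following holds.
\begin{enumerate}[($\alpha$)]
\item[($\alpha$)] $f$ splits over the open disc formed by $e$ and all that lies beyond it.
\item[($\beta$)] $d>0$ on $e$, and $\sigma_e=1+\sum\varepsilon_b$, summed over the tails beyond $e$. Each of these $\varepsilon_b$ is $\ge0$.
\end{enumerate}
We argue by induction from the leaves. Let $v$ be the end of $e$ away from the spine. If $d(v)>0$, all edges beyond $v$ and adjacent to it are of type ($\beta$), and (A) gives ($\beta$) for $e$. If $d(v)=0$, none of them is of type ($\beta$), since $\delta$ would increase toward $v$. So by (B) the residue curve is a $G_y$-cover of an affine line. If $G_y=1$, we have ($\alpha$). Otherwise $v$ is a tail, and Lemma \ref{lower}(i) gives ($\beta$). This proves the claim.

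By (B), either $\varepsilon_b\ge1/(p-1)$, in which case we call $b$ \emph{essential}, or $\varepsilon_b=0$. In the second case $G_y$ has order $p$ and is totally ramified at $e$, by Lemma \ref{lower}(i).

\smallskip
\emph{Step 4. The spine.}
Parametrize the spine by $\tau=\log|x|$. The local equations give $\delta=1+\tau$ for $\tau\gg0$, and $\delta=1-\tau$ for $\tau\ll0$. At a vertex of the spine with $\delta>0$, (A) shows that $d\delta/d\tau$ jumps upward by the sum of the $\varepsilon_b$ over the tails attached there. Coming in from $\infty$, we thus have $\delta\ge1+\tau$ for as long as $\delta>0$. Coming in from $0$, we have $\delta\ge1-\tau$ in the same way. So $\delta>0$ on the whole spine, and the set $\Gamma^+$ where $d>0$ is connected.

Choose a point $x_b\in K$ in the closed disc defined by $b$, and put $\tau_b=\log|x_b|$. The path from $b$ meets the spine at $\tau_b$. Comparing the two ends of the spine, we get
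\begin{equation}\label{spine}
\sum_b\varepsilon_b=2,\qquad\delta(\tau)=1+\tfrac12\sum_b\varepsilon_b|\tau-\tau_b|\ \ge\ 1-\tau.
\end{equation}
Hence $\sigma_e\le3$ for all $e$, and the number $n$ of essential tails satisfies $1\le n\le2p-2$. Number them $1,\ldots,n$, with $\tau_1\le\cdots\le\tau_n$. By \eqref{spine},
\begin{equation}\label{gap}
|\tau_b-\tau_c|\le2(p-1)\,\delta(\tau_b)\qquad(1\le b,c\le n).
\end{equation}
On the path from $b$ to the spine, $\delta$ rises from $0$ to $\delta(\tau_b)$ with derivative $\le3$. So we can choose a radius $r_b\in|K^\times|$, inside the edge leaving $b$, with
\begin{equation}\label{radius}
\log(r_b/|x_b|)<-\delta(\tau_b)/4.
\end{equation}
For $1\le b\le n$, let $\Delta_b$ be the closed disc and $C_b$ the circle of center $x_b$ and radius $r_b$. The $\Delta_b$ are disjoint. Let $U\ni0,\infty$ be the affinoid complement of the corresponding open discs.

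Let $Z$ be a connected component of $f^{-1}(U)$, and $J$ its stabilizer. The tree $\Gamma\cap U$ consists of $\Gamma^+\cap U$ and the subtrees rooted at inessential tails. By Step 3, each component above such a subtree is attached to exactly one edge above $\Gamma^+$. So $Z\cap f^{-1}(\Gamma^+)$ is connected, and $T_y$ is a constant group $T$ on it. Thus $T\lhd J$, and $T$ is the inertia group at every point of $Z$ above $0$ or $\infty$.

\smallskip
\emph{Step 5. Removing the branch point $0$.}
The action of $J$ on $T$ defines a twisted form $\sT$ of $\Z/p$. It is lisse on all of $U$, and it acts by automorphisms on the $J$-torsor $Z$. Put $\sL=\sT\otimes_{\F_p}\mathcal O_U$. Sections of $\sL$ have well defined absolute values, and there is an Artin--Schreier sequence $0\to\sT\to\sL\to\sL\to0$.

The ring $\mathcal O(U)$ is principal. Its units, up to constants and units $1+u$ with $|u|<1$, are the functions $\prod_b(1-x/x_b)^{\nu_b}$ with $\sum\nu_b=0$ \cite[Ch.~2]{FvdP}. So $\sL$ has a generator $z$ for which $z^{p-1}$ is such a product. Near $0$, the torsor $Z$ is induced from the $\sT$-torsor of the section $\beta z/x$, for some $\beta\in\F_p^\times s$. Put
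$$g:=-\frac{\beta z}{x}\prod_{b=1}^n\Bigl(1-\frac x{x_b}\Bigr)^{m_b},\qquad\mu_b:=m_b+\frac{\nu_b}{p-1},\qquad S_b:=\sum_{c\le b}\mu_c.$$
We choose the integers $m_b$ successively so that
$$4+8(p-1)S_{b-1}\le\mu_b<6+8(p-1)S_{b-1}.$$
There are two choices for $m_n$, so we can arrange that the integer $h:=S_n-1$ is prime to $p$. By induction $S_b\le(8p)^b$. Thus $3\le h\le c_0$. The section $g$ has a pole of order $h$ at $\infty$, and $g+\beta z/x$ is regular at $0$.

Now let $x\in C_b$. By \eqref{spine}, $\log|\beta/x|=1-\tau_b\le\delta(\tau_b)$. For $c>b$ we have $|1-x/x_c|\le1$. For $c<b$ we have $\log|1-x/x_c|\le\tau_b-\tau_c$. So \eqref{gap} and \eqref{radius} give
$$\log|g|<\delta(\tau_b)\bigl(1+2(p-1)S_{b-1}-\mu_b/4\bigr)\le0\quad\text{on }C_b.$$
Hence the $\sT$-torsor of $g$ is trivial on each $C_b$.

Twist $Z$ by this torsor, to get a $J$-Galois cover $Z'$ of $U$. It is unramified at $0$. At $\infty$ it has inertia group $T$ and slope $h$. It is connected, because $Z'/T=Z/T$ is connected and $T$ is an inertia group. Over each $C_b$ it is isomorphic to $Z$. Glue $\Ind^GZ'$ over $U$ to $Y$ over the $\Delta_b$, using these isomorphisms. The components over $U$ and over the $\Delta_b$ meet one another exactly as they do in $Y$, so the result is connected. By rigid GAGA it is a $G$-cover of $\A^1_K$, with inertia group $T$ and slope $h$. Finally, $T$ is conjugate to $\gen t$.
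\end{proof}

\section{A generation theorem for finite groups}
We begin with a consequence of the classification. The related question of which Sylow subgroups lie in a unique maximal subgroup is studied in \cite{BBGT}.

\begin{lem}\label{unique}
Let $S$ be a nonabelian simple group, and let $t\in\Aut(S)$ have odd prime order $p$. If $t$ lies in only one maximal subgroup $M$ of $A:=S\gen t$, then $A$ has cyclic Sylow $p$-subgroups.
\end{lem}
\begin{proof}
Suppose that a Sylow $p$-subgroup $R\ni t$ is not cyclic. The group $M$ contains $R$ and every proper $t$-invariant subgroup of $S$, but it does not contain $S$.

\smallskip
(a) \emph{$S=\Alt_n$.} Here $t\in S$ and $n\ge2p$. Suppose $t$ has at least three orbits. Choose two of them so that some third one has length $p$. The alternating groups on the complements of these two orbits generate $S$. Otherwise $n=2p$. Then $t$ preserves a partition into $2$ blocks and a partition into $p$ blocks, and the two stabilizers generate $S$.

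\smallskip
(b) \emph{$S$ is sporadic, or ${}^2F_4(2)'$.} Again $t\in S$. By the lists of maximal subgroups \cite{ATLAS,Wi}, $R$ lies in at least two of them unless $(S,p)=(J_3,3)$. In that case $M$ is the solvable group $3^{2+1+2}{:}8$. But every element of order $3$ in $J_3$ lies in a subgroup $3\times\Alt_6$ or $\PSL_2(17)$.

\smallskip
(c) \emph{$S$ is of Lie type in characteristic $p$}, other than ${}^2G_2(3)'\cong\PSL_2(8)$. Then $t$ normalizes a Borel subgroup $B$. If the twisted rank is $\ge2$, then $t$, having odd order, is intransitive on the nodes of the diagram. So two proper $t$-invariant parabolic subgroups generate $S$.

In rank one, $B$ is maximal, so $M\cap S=B$. If $t\notin S$, it is a field automorphism \cite[4.9.1]{GLS}, and it normalizes a second Borel subgroup. If $t\in S$, it lies in one of the following proper subgroups, none of which is contained in $B$:
\begin{itemize}
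\item $\PSL_2(p)$, when $S=\PSL_2(q)$ (here $q>p$, as $R$ is not cyclic);
\item $\SU_2(q)$ or $\mathrm{SO}_3(q)$, when $S=\PSU_3(q)$;
\item ${}^2G_2(3)$ or $2\times\PSL_2(q)$, when $S={}^2G_2(q)$.
\end{itemize}

\smallskip
(d) \emph{$S$ is of Lie type in characteristic $\ell\ne p$}, and is not covered above. Suppose $t$ normalizes a proper parabolic subgroup. The number of its opposites is a power of $\ell$, so $t$ normalizes one of them, and the two generate $S$. Hence $t$ normalizes no proper parabolic subgroup. By the Borel--Tits theorem \cite[3.1.3]{GLS}, $C_S(t)$ has order prime to $\ell$. Field, graph and graph-field automorphisms centralize nontrivial $\ell$-elements \cite[4.7.3, 4.9.1, 4.9.2]{GLS}. So $t$ is inner-diagonal, and it is regular semisimple in the adjoint algebraic group.

A regular semisimple element has order at least the Coxeter number. So either $p$ does not divide the order of the Weyl group, or the type is $A_{p-1}$. It follows that $R$ is abelian, unless
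$$S=\PSL_p^\epsilon(q),\qquad p\mid q-\epsilon,$$
where $\epsilon=\pm1$ distinguishes linear from unitary groups. In this exceptional case, a lift of $t$ to $\GL^\epsilon_p(q)$ has eigenvalues $\lambda,\lambda\omega,\ldots,\lambda\omega^{p-1}$, with $\omega$ of order $p$. If moreover $t\in S$, we may take $\lambda=1$. Then $t$ is central in a monomial Sylow $p$-subgroup of $S$.

Suppose first that $t$ is central in a Sylow subgroup, which we take as $R$. Then $M$ contains $N_A(Q)$ for all $1\ne Q\le R$, so $M$ is strongly $p$-embedded. Also $A$ has $p$-rank $\ge2$. By \cite[7.6.1]{GLS}, the only pairs $(S,p)$ with these properties outside (a)--(c) are $(\PSL_2(8),3)$, $({}^2B_2(32),5)$ and $(\PSL_3(4),3)$. For the first two, $A=S$ has cyclic Sylow $p$-subgroups. For the third, with $t\in S$, the element $t$ lies in a Borel subgroup. Each is a contradiction.

There remains the exceptional case with $t\notin S$. Then $A=\PGL_p^\epsilon(q)$, and $t$ is irreducible, so it lies in a torus of order $(q^p-\epsilon)/(q-\epsilon)$. The normalizer of this torus is maximal in $A$ \cite{KL,BHR}, so it is $M$. Its order has $p$-part $p^2$, whereas $|R|\ge p^p$.
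\end{proof}

Let $a$ be a $p$-element of a finite group $H$. We call $(H,a)$ a \emph{basic pair} if
\begin{enumerate}[\rm(i)]
\item $a$ lies in exactly one maximal subgroup $M$ of $H$, and $M$ is not normal;
\item $H/O_p(H)$ has cyclic Sylow $p$-subgroups, and the image of $a$ in it has order $p$.
\end{enumerate}

\begin{lem}\label{basic}
If $(H,a)$ is basic, then $\sigma(H,a)\le c_0\,\ord(a)/p$.
\end{lem}
\begin{proof}
For $g\notin M$, the conjugate $a^g$ lies only in $M^g\ne M$. So $H=\gen{a,a^g}$. Theorem \ref{cyclic} gives an $H/O_p(H)$-cover of slope $\le c_0$, whose inertia group is the image of $\gen a$. Lift its local character to a surjection $I(\infty)\to\gen a$ of slope $\le c_0\,\ord(a)/p$, and apply Lemma \ref{lift}. The image of the lift contains $a$ and maps onto $H/O_p(H)$. Since $H$ is not a $p$-group, $O_p(H)\gen a$ is proper, so $O_p(H)\le M$. The image is therefore not contained in $M$, and it is $H$.
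\end{proof}

We need the following form of Wielandt's Zipper Lemma, due to Guralnick and Tracey \cite{GT} and building on a theorem of Flavell. \emph{If a subgroup $P$ normally generates a finite group $G$, and lies in at least two maximal subgroups, then $G$ is generated by the proper subgroups $H\ge P$ with $H=\gen{P^H}$.}

\begin{thm}\label{generate}
Suppose the $p$-subgroup $P$ normally generates $G$. Then $G$ is generated by $P$ together with the subgroups $H$ for which $(H,a)$ is basic for some $a\in P$.
\end{thm}
\begin{proof}
We use induction on $|G|$, and then on $|P|$. We may assume $G\ne P$. By the Zipper Lemma and induction, we may assume that $P$ lies in a unique maximal subgroup $M$. It is not normal, because $G=\gen{P^G}$. Let $N$ be its core, and let bars denote images modulo $N$. Let $L$ be a minimal normal subgroup of $\bar G$. Then $L\not\le\bar M$, so $\bar G=L\bar P$. As $\bar G$ is not a $p$-group, no such $L$ is a $p$-group. Thus $O_p(\bar G)=1$.

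Choose $a\in P$ whose image $t$ in $\bar G$ has order $p$. Let $H$ be the smallest subnormal subgroup of $G$ containing $a$, so that $H=\gen{a^H}$. The subnormal subgroup $\bar H$ is not a $p$-group, so $\bar H\cap L\ne1$. This intersection is subnormal in $L$, hence normal in $L$, and its $\bar P$-conjugates generate $L$. So $\gen{H,P}\not\le M$, and $\gen{H,P}=G$. By induction we are done, unless $H=G$ and $P=\gen a$. In that case we show that $(G,a)$ is basic.

Choose a Sylow $p$-subgroup $R$ of $N$ normalized by $a$. By the Frattini argument $G=N\cdot N_G(R)$. So $N_G(R)$ contains $a$ and does not lie in $M$, whence $R\lhd G$. It follows that $R=O_p(G)$ and $a^p\in R$, and that $G/R$ and $\bar G$ have isomorphic Sylow $p$-subgroups. It remains to see that those of $\bar G=L\gen t$ are cyclic. Note that $t$ lies in a unique maximal subgroup of $\bar G$.

If $L$ is abelian, its order is prime to $p$, and we are done. Suppose it is not. Then $p$ is odd, since $\bar G$ is generated by two conjugates of $t$ and is not dihedral. If $L$ is not simple, then $\bar G\cong S\wr\gen t$ with $S$ simple. The subgroups $S_0\wr\gen t$, for proper $S_0<S$, contain $t$ and generate $\bar G$, which is impossible. So $L$ is simple. Its centralizer is a normal $p$-subgroup, hence trivial, and Lemma \ref{unique} applies.
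\end{proof}

\section{Bounds for the slopes}
Raynaud \cite{Ra} proved that a group has a cover as soon as it is generated by its $p$-elements. How small the ramification can be made has been studied for particular classes of groups. Pries \cite{Pr} obtains covers with small conductor for $p$-pure groups with Sylow subgroups of order $p$. For $\PSL_2(p)$ and for alternating groups, see \cite{BP,MP}. The minimal genus of certain metabelian covers is computed in \cite{Gr,KM}. Explicit local systems, such as the one in \cite{KRT}, have slopes close to $1$, but they exist only for special groups.

The mere finiteness of $\sigma(G,P)$ in the next theorem is the purely wild case of Abhyankar's inertia conjecture, see \cite{HOPS}. Our concern is the bound, whose order of growth is optimal for every $P$, by Lemma \ref{lower}(ii).

\begin{thm}\label{general}
For each $p$-group $P\ne1$ there is a constant $C(P)$ with the following property. Every finite group $G$ normally generated by $P$ has a $G$-cover with inertia group $P$ and slope at most $C(P)\log|G|$. Its genus is at most $1+\frac12C(P)\,|G|\log|G|$.
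\end{thm}
\begin{proof}
We may assume $G\ne P$, since for $G=P$ Theorem \ref{patch} applies to the cyclic subgroups. By Theorem \ref{generate}, there are basic pairs $(H_i,a_i)$ with $a_i\in P$ and $G=\gen{P,H_1,\ldots,H_n}$. If $n$ is minimal, each $H_i$ enlarges the group generated by $P$ and its predecessors. So $n\le\log_2|G|$. By Lemma \ref{basic}, $\sigma(H_i,a_i)\le c_0|P|$. Now apply Theorem \ref{patch}.
\end{proof}

For simple groups the logarithm can be removed.

\begin{thm}\label{simple}
For each prime $p$ there is a constant $C_p$ with the following property. Every finite simple group $G$ of order divisible by $p$ has a $G$-cover with inertia group of order $p$ and slope at most $C_p$. Its genus is at most $1+\frac12C_p|G|$.
\end{thm}
\begin{proof}
By Theorem \ref{general}, we may ignore any finite set of groups.

\smallskip
\emph{Case 1. Bounded rank.} We prove slightly more. Let $G$ be quasisimple, with $\bar G=G/Z(G)$ of Lie type and of rank $\le r$. Let $t\in G$ be any noncentral element of order $p$. We show that $\sigma(G,t)$ is bounded in terms of $p$ and $r$.

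Let $\sB$ be the set of $H\le G$ for which $(H,t)$ is basic. It is stable under conjugation by $C_G(t)$. By Theorem \ref{generate}, the set
$$X:=C_G(t)\cup\bigcup_{H\in\sB}H$$
generates $G$. The centralizer of $t$ in $\bar G$ contains either the center of a Sylow subgroup in the defining characteristic, or a maximal torus. Also $|Z(G)|$ is bounded in terms of $r$. So for $\bar G$ large, the image of $X$ in $\bar G$ has at least $|\bar G|^\eta$ elements, with $\eta=\eta(r)>0$.

The Product Theorem \cite{PS,BGT} says that a generating set $Y$ of $\bar G$ has $Y^3=\bar G$ or $|Y^3|\ge c|Y|^{1+\varepsilon}$, where $c,\varepsilon>0$ depend only on $r$. Since $Z(G)\subset X$, we get $X^m=G$ with $m$ bounded. Move the factors from $C_G(t)$ to the left. Then every $g\in G$ has the form $c\,h_1\cdots h_j$, with $c\in C_G(t)$, $j\le m$ and $h_i\in H_i\in\sB$. Hence $t^g\in\gen{t,H_1,\ldots,H_j}$.

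By \cite{GS}, $G$ is generated by a number of conjugates of $t$ which is bounded in terms of $r$. So $G$ is generated by $t$ and boundedly many members of $\sB$. Lemma \ref{basic} and Theorem \ref{patch} now bound $\sigma(G,t)$.

\smallskip
\emph{Case 2. $G=\Alt_n$ with $n\ge6p$.} Partition the $n$ points into blocks $B_1,\ldots,B_u$ of size $2p$, with $u\ge3$, and a remainder $B_0$ of size $<2p$. Let $t$ fix $B_0$ pointwise, and act as a product of two disjoint $p$-cycles on each other block. Identify $B_1,\ldots,B_u$ compatibly with $t$. Define three subgroups:
\begin{itemize}
\item $K_1\cong\Alt_{4p}$ acts diagonally on $B_1\cup B_2,\ B_3\cup B_4,\ldots$;
\item $K_2\cong\Alt_{4p}$ acts diagonally on $B_2\cup B_3,\ B_4\cup B_5,\ldots$;
\item $K_3$ is the alternating group on $B_0\cup B_1\cup B_2$.
\end{itemize}
Each fixes all other points. The element $t$ induces a nontrivial inner automorphism of each $K_i$, so it normally generates $K_i\gen t$. These three groups have order bounded in terms of $p$. By Theorem \ref{general}, the $\sigma(K_i\gen t,t)$ are bounded.

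Suppose $\gen{K_1,K_2,K_3}$ contains the alternating group on $B_j$, where $2\le j<u$. Conjugating by $K_1$ or $K_2$, we see that it contains the alternating group on $B_j\cup B_{j+1}$. So the $K_i$ generate $\Alt_n$, and Theorem \ref{patch} bounds $\sigma(\Alt_n,t)$.

\smallskip
\emph{Case 3. Classical groups of large rank.} It suffices to treat the quasisimple group $G=\SL(V)$, $\SU(V)$, $\mathrm{Sp}(V)$ or $\Omega(V)$, and pass to the simple quotient. In the linear case, choose a basis $e_1,\ldots,e_n$ of $V$, and put $V_0=0$. In the other cases, write $V$ as the orthogonal sum of hyperbolic planes $\gen{e_i,f_i}$, $1\le i\le n$, and an anisotropic space $V_0$. We may assume $n\ge6p$. Permuting the indices embeds $\Alt_n$ in $G$. Take $t\in\Alt_n$ as in Case 2.

Let $L<G$ be the group of the same type on the span of $V_0$ and the basis vectors with index in $B_1\cup B_2$. It is quasisimple, of rank bounded in terms of $p$. We have $t=t_1t_2$, where $t_1\in L$ and $t_2\notin L$ have order $p$, and $t_2$ centralizes $L$. Case 1 gives an $L$-cover $\rho$ of bounded slope, with inertia group $\gen{t_1}$. Extend its local character, through $t_1\mapsto t_2$, to a character $\chi:\pi\to\gen{t_2}$. Since $L$ is perfect, $\rho\chi$ is an $L\times\gen{t_2}$-cover. It has inertia group $\gen t$, and the same slope as $\rho$.

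Each root subgroup of $G$ involves at most two indices, so it lies in an $\Alt_n$-conjugate of $L$. Thus $G=\gen{\Alt_n,L\gen t}$. Case 2 and Theorem \ref{patch} now bound $\sigma(G,t)$.

\smallskip
By the classification, these three cases cover all but finitely many $G$.
\end{proof}

\begin{cor}\label{locsys}
For each prime $p$ there is a constant $C'_p$ with the following property. Let $G$ be a finite quasisimple group with $|G/Z(G)|$ divisible by $p$, and let $V$ be a faithful $\overline{\Q_\ell}$-representation of $G$, $\ell\ne p$. Then over some finite extension of $\F_p$ there is a local system on $\A^1$ with $G_{geom}=G_{arith}=G$, acting through $V$, all of whose $I(\infty)$-slopes are at most $C'_p$. In particular, its Swan conductor is at most $C'_p\dim V$.
\end{cor}
\begin{proof}
A $G$-cover over $\overline{\F_p}$ descends, with its $G$-action, to a finite field. So it suffices to find a $G$-cover of bounded slope. If $G$ is a quotient of one of the groups $\SL(V')$ or $\SU(V')$ of Case 3, we have already done this. Otherwise $Z:=Z(G)$ has order bounded in terms of $p$.

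Take a $G/Z$-cover as in Theorem \ref{simple}. It lifts to $G/O_p(Z)$, because $H^2(\A^1,Z/O_p(Z))=0$. The kernel has order prime to $p$, so the slope is unchanged. The new inertia group is the product of a group of order $p$ and a central group of order prime to $p$. So the local homomorphism lifts to $G$, with its slope multiplied by at most $|Z|$. Lemma \ref{lift} gives a global lift with this local behavior. It is surjective, because $G$ is perfect and $Z$ is central.
\end{proof}

\end{document}
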